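\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{cor}[Theorem]{Corollary}
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{prop}[Theorem]{Proposition}
\newtheorem{claim}[Theorem]{Claim}
\newtheorem{conjecture}[Theorem]{Conjecture}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\U{{\mathcal U}}
\def\cC{{\mathcal C}}
\def\cG{{\mathcal G}}
\def\cR{{\mathcal R}}
\def\cT{{\mathcal T}}
\def\hH{\widehat H}
\def\ncl#1{\langle\!\langle #1\rangle\!\rangle}

\begin{document}

\title{On Wall's conjecture for linear $PD(3)$ groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finitely presented linear $PD(3)$ group is the fundamental group of a closed aspherical $3$-manifold as soon as one of its finitely generated subgroups of infinite index is not free. In particular, a single surface subgroup suffices. This gives an algebraic characterisation of the fundamental groups of closed aspherical $3$-manifolds.
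\end{abstract}

\maketitle

\section{Introduction}

The fundamental group of a closed aspherical $3$-manifold is now known to have many strong algebraic properties. It contains a surface subgroup, by geometrisation and the work of Kahn and Markovic \cite{KM}. It is virtually residually $p$ for almost all primes $p$ \cite{AF}, and its cyclic subgroups are separable \cite{Ham}. It is also linear, the last case having been treated recently by Wise \cite{Wi} and by Wu and Ye \cite{WY}. We show that such properties, together with Poincar\'e duality, characterise these groups.

A group $G$ is a {\it $PD(n)$ group} if it is of type $FP$ and $H^*(G;\Z G)$ is infinite cyclic and concentrated in degree $n$. It is {\it orientable} if it acts trivially on $H^n(G;\Z G)$. The relative notion of a {\it $PD(n)$ pair} is due to Bieri and Eckmann \cite{BE}. A {\it surface subgroup} is a subgroup isomorphic to the fundamental group of a closed orientable surface of positive genus.

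\begin{conjecture}[Wall, see \cite{Wa}]\label{conj}
Every finitely presented $PD(3)$ group is the fundamental group of a closed aspherical $3$-manifold.
\end{conjecture}

The analogue in dimension $4$ has recently been disproved \cite{OA2}. In dimension $3$, work of Bowditch, Hillman and Thomas settles the case of a group with a non-trivial normal $FP_2$ subgroup of infinite index (see \cite{Bow}, \cite{Hil}). For word hyperbolic groups the statement is Cannon's conjecture. Markovic \cite{Mar} proved it in the presence of enough quasiconvex surface subgroups, and a general proof is given in \cite{OA1}. The latter also covers atoroidal $CAT(0)$ groups, by \cite{KK2}. Without curvature assumptions, Kapovich and Kleiner \cite{KK} showed how to find surface subgroups inside one-ended $FP_2$ subgroups, and proposed to use them to build a Haken hierarchy. However, a surface subgroup need not give any splitting with which to start.

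Our main result requires neither a splitting nor a curvature assumption.

\begin{Theorem}\label{th:main}
A group is the fundamental group of a closed aspherical $3$-manifold if and only if it is a finitely presented $PD(3)$ group which is linear over some field and has a finitely generated subgroup of infinite index which is not free.
\end{Theorem}

\begin{cor}
Conjecture \ref{conj} holds for linear groups which contain a surface subgroup.
\end{cor}

We do not settle Conjecture \ref{conj} in general. For linear groups, the case that remains is the one in which all finitely generated subgroups of infinite index are free.

Linearity is used only through finite quotients. Recall that a subgroup is {\it separable} if it is closed in the profinite topology.

\begin{Theorem}\label{th:resp}
Let $G$ be a finitely presented $PD(3)$ group which is virtually residually $p$ for some prime $p$. Suppose that some surface subgroup of $G$ contains a non-trivial cyclic subgroup which is separable in $G$. Then $G$ is the fundamental group of a closed aspherical $3$-manifold.
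\end{Theorem}

The main step is to drill out a curve lying on the surface. A group is {\it locally indicable} if each of its non-trivial finitely generated subgroups maps onto $\Z$.

\begin{Theorem}\label{th:drill}
Let $G$ be a finitely presented orientable $PD(3)$ group, and let $C$ be a non-trivial separable cyclic subgroup contained in a surface subgroup. Then there are a finite index subgroup $G'\leq G$, an orientable $PD(3)$ pair $(\Pi,\Z^2)$ and a primitive element $\mu\in\Z^2$ such that $\Pi/\ncl{\mu}\cong G'$ and $\ncl{\mu}$ is locally indicable.
\end{Theorem}

The strategy of drilling in a finite cover, realising the resulting pair and filling again is due to Groves, Ha\"issinsky, Manning, Osajda, Sisto and Walsh \cite{GH}. They drill residually finite hyperbolic groups, using the sphere at infinity to find the torus. Here the torus comes from the surface subgroup. To realise the drilled pair we use the following auxiliary result, which follows the programme of \cite{KK} and of which we include a proof.

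\begin{Theorem}\label{th:pair}
Let $(H;S_1,\dots,S_k)$, $k\geq1$, be an orientable $PD(3)$ pair with $H$ locally indicable. Then $H$ is the fundamental group of a compact orientable $3$-manifold whose boundary components represent $S_1,\dots,S_k$.
\end{Theorem}

The paper is organised as follows. Section \ref{sec:li} gives a criterion for local indicability. Theorem \ref{th:pair} is proved in \S\ref{sec:pair} and Theorem \ref{th:drill} in \S\ref{sec:drill}. Theorems \ref{th:resp} and \ref{th:main} are deduced in \S\ref{sec:end}.

\section{Locally indicable subgroups of $PD(3)$ groups}\label{sec:li}

In this section $D$ is an orientable $PD(3)$ group. We prove the following.

\begin{prop}\label{prop:li}
$(1)$ A finitely generated locally indicable subgroup of infinite index in $D$ is of type $FP$.

$(2)$ If $D$ has a homomorphism with locally indicable kernel to a torsion-free residually $p$ group, then every subgroup of infinite index in $D$ is locally indicable.
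\end{prop}

We first fix some notation. Let $D$ act freely and cocompactly on a connected $2$-complex $X$ with $H_1(X)=0$. Let $A$ be a non-trivial $d$-generator subgroup of infinite index. By \cite{St2}, $\operatorname{cd}A\leq2$, so there is a projective resolution
$$0\to P\to \Z A^d\to\Z A\to\Z\to0 .$$

Let $N\subset X$ be a connected $A$-invariant subcomplex with $N/A$ compact. A component $Y$ of $X\setminus N$ is {\it deep} if it lies in no bounded neighbourhood of $N$. Its stabiliser in $A$ is then called an {\it end group} of $A$. This stabiliser acts cocompactly on the frontier of $Y$, which is connected because $H_1(X)=0$, and infinite because $X$ has one end. So end groups are finitely generated and infinite.

For an $A$-module $V$ and $i=0,1$, let $H^i_\infty(V)$ be the cohomology of the $V$-valued cochains on $X/A$ modulo the finitely supported ones. This is $H^i(D;\operatorname{Coind}V/\operatorname{Ind}V)$. Shapiro's lemma and duality identify $H^1_c(X/A;V)$ with $H_2(A;V)$ and give an exact sequence
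\begin{equation}\label{eq:ends}
H^0_\infty(V)\to H_2(A;V)\to H^1(A;V)\to H^1_\infty(V)\to H_1(A;V).
\end{equation}
If $H^0_\infty(V)\neq0$, then some end group fixes a non-zero vector of $V$.

We write $\U(Q)$ for the algebra of operators affiliated to the von Neumann algebra of a group $Q$, and use its additive dimension function \cite[Chapter 8]{Lu}.

\begin{lemma}\label{lem:dim}
Let $\rho:A\to Q$ be an epimorphism onto a non-trivial torsion-free group whose kernel contains no end group. Then $\dim \U(Q)\otimes_AP\leq d-1$.
\end{lemma}

\begin{proof}
Put $\U=\U(Q)$. For $1\neq q\in Q$ the element $q-1$ is invertible in $\U$. Hence $H_0(A;\U)=0$ and $H^0_\infty(\U)=0$. By \eqref{eq:ends},
$$\dim H_2(A;\U)\leq\dim H^1(A;\U)=\dim H_1(A;\U).$$
The equality holds because $\U$ is a self-injective ring with involution. By additivity, $\dim\U\otimes_AP=d-1-\dim H_1(A;\U)+\dim H_2(A;\U)\leq d-1$.
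\end{proof}

\begin{lemma}\label{lem:stable}
If some end group of $A$ is locally indicable and of type $FP$, then $H_1(A;\Q)\neq0$.
\end{lemma}

\begin{proof}
Let the end group be $S$, the stabiliser of $Y_0$. Choose $Y_0\supset Y_1\supset\cdots$, where $Y_k$ is a deep component of the complement of the $k$-neighbourhood of $N$. Let $S\geq S_1\geq S_2\geq\cdots$ be the stabilisers. We claim that this sequence is eventually constant.

Put $V_k=\Q[S/S_k]$. Define an $S$-equivariant $V_k$-valued function $f_k$ on the vertices of $X$ by giving it the value $sS_k$ on $sY_k$, for $s\in S$, and $0$ elsewhere. Then $\delta f_k$ defines a class in $H^1_c(X/S;V_k)=H_2(S;V_k)$. Since $S$ is $FP$, the functor $H_2(S;-)$ commutes with products. So all these classes have representatives $\delta f_k'$ supported in a single $S$-finite set, with $f'_k$ equivariant and $f'_k-f_k$ of $S$-finite support. Choose $j$ so that $Y_j$ misses that set. For $k\geq j$ the function $f_k'$ is constant on $Y_j$, and its value is the coset $S_k$ because $Y_k$ is deep. By equivariance $S_j\leq S_k$, which proves the claim.

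There is a non-zero homomorphism $S_j\to\Q$. It gives a cocycle on $Y_j/S_j\subset X/A$ which is not a coboundary on any $Y_k/S_j$, $k\geq j$. Its extension by zero shows that $H^1_\infty(\Q)\neq0$. Now apply \eqref{eq:ends}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:li}]
(1) We argue as Jaikin-Zapirain and Linton do in \cite{JL}. If $A$ is locally indicable, then $\U(A)$ contains a division ring $\mathcal D\supset\Z A$, by the Atiyah conjecture for such groups \cite{JLA}. By Lemma \ref{lem:dim} with $\rho$ the identity, finitely many elements of $P$ span $\mathcal D\otimes_AP$. Write $P$ as a summand of a free module. A coordinate which vanishes on these elements vanishes on $P$. Thus $P$ is a summand of a finitely generated free module.

(2) Suppose that $H_1(A;\Q)=0$, and let $\rho:A\to Q$ be the restriction of the given homomorphism, with $Q=\rho(A)$. Then $Q\neq1$. The image of $\Z\otimes_AP\to\Z^d$ has rank $d$. As $P$ is projective, there are therefore maps $\Z A^d\to P\to\Z A^d$ whose composite becomes the identity under the augmentation. This composite is invertible over the local ring $\F_p[Q']$ for each finite $p$-quotient $Q'$ of $Q$, and hence over $\Q[Q']$. By L\"uck's approximation theorem \cite[Chapter 13]{Lu} it has rank $d$ over $\U(Q)$ (cf.\ \cite{BLLS}). So $\dim\U(Q)\otimes_AP\geq d$.

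By Lemma \ref{lem:dim}, some end group lies in $\ker\rho$. It is locally indicable, and is $FP$ by (1). This contradicts Lemma \ref{lem:stable}.
\end{proof}

Part (1) allows us to apply the following theorem of Kapovich and Kleiner.

\begin{prop}[{\cite[Theorem 1.1 and \S7]{KK}}]\label{prop:kk}
$(1)$ The complement of any large neighbourhood of a surface subgroup $\Sigma$ in the Cayley graph of $D$ has exactly two deep components, and $\Sigma$ preserves each of them.

$(2)$ A one-ended $FP$ subgroup $A$ of infinite index acts cocompactly on a connected subgraph such that each complementary component is deep and has a surface subgroup as its stabiliser in $A$.
\end{prop}

By the theorems of Grushko and Stallings, a non-free $FP$ subgroup of infinite index has a one-ended free factor, and so contains a surface subgroup.

\section{Realisation of locally indicable $PD(3)$ pairs}\label{sec:pair}

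The goal of this section is to prove Theorem \ref{th:pair}. Let $D$ be the double of $H$ along the $S_i$. It is an orientable $PD(3)$ group. It is locally indicable, since the folding map $D\to H$ has free kernel. So its finitely generated subgroups are $FP$.

We say that the pair is {\it small} if $H$ has no non-trivial splitting over a surface subgroup in which every $S_i$ is elliptic.

\begin{lemma}\label{lem:small}
It suffices to prove Theorem \ref{th:pair} for small pairs.
\end{lemma}

\begin{proof}
The vertex groups of such a splitting form orientable $PD(3)$ pairs \cite[\S8]{BE}, and manifolds realising them can be glued together. So we need only bound the number of times that we can split. A vertex pair produced in this way whose group is a closed surface group is a twisted $I$-bundle, and is a leaf of the graph of groups. The number of these leaves plus the first Betti number of the graph is at most $\dim H^1(H;\F_2)$. It remains to bound the number of other vertices.

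Fix a closed irreducible $3$-manifold $L$ with a map of non-zero degree to $K(D,1)$. One is obtained by representing the fundamental class by a manifold and taking a prime summand. Model $K(D,1)$ on the splitting, with bicollared surfaces as edge spaces, and homotope the map so that their preimage is incompressible \cite[Chapter 6]{Hem}. By Kneser--Haken finiteness, the number of complementary pieces which are not products is bounded in terms of $L$. Over each vertex some piece has non-zero degree. If this piece is a product, then an edge group has finite index in the vertex group, which is therefore a closed surface group.
\end{proof}

Let $\hH$ be obtained from $H$ by amalgamating $S_i\times\Z/2$ along each $S_i$. It contains $D$ with index $2$, and acts on the Bass--Serre tree $\cR$ of the double. We call the edges of $\cR$ {\it mirrors}. Each mirror $m$ is inverted by an involution $r_m$ whose centraliser in $D$ is the stabiliser $S_m$ of $m$ in $D$. The group $H$ is the stabiliser of a vertex $o$.

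Give $\hH$ a word metric, and write $Z\preceq Z'$ if $Z$ lies in a bounded neighbourhood of $Z'$. A {\it plane} is a coset $P=g\Sigma$ of a surface subgroup $\Sigma\leq D$. By Proposition \ref{prop:kk}(1) it divides $\hH$ into two {\it half-spaces} $P^\pm$, which we choose equivariantly. We have $P\preceq P^\pm$. Moreover, each half-space lies in a bounded neighbourhood of a connected subset of itself which is as far from $P$ as we wish. We call such a subset a {\it deep part}.

A set $Z$ {\it crosses} $P$ if neither $Z\preceq P^+$ nor $Z\preceq P^-$. A family of planes is {\it cross-connected} if any two members are joined by a chain of members, each crossing the next (cf.\ \cite{SS2}). All our families are contained in finitely many $\hH$-orbits, and so are locally finite.

\begin{lemma}\label{lem:cross}
$(1)$ If $P'\preceq P^+$, then $P^-\preceq P'^\epsilon$ for some sign $\epsilon$. In particular crossing is symmetric, and planes $P_1\preceq P^+$ and $P_2\preceq P^-$ do not cross.

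$(2)$ If $P$ crosses no member of a cross-connected family $\cC$, then $\bigcup\cC$ does not cross $P$.
\end{lemma}

\begin{proof}
(1) A sufficiently deep part of $P^-$ is connected and far from $P'$, so it lies in a half-space of $P'$.

(2) A member far from $P$ lies in a half-space of $P$. The others lie in finitely many orbits of the stabiliser of $P$. So there is a $c$ such that each member lies in the $c$-neighbourhood of a half-space of $P$. By (1), this half-space is the same for members which cross.
\end{proof}

The proof of (1) shows that half-spaces of non-crossing planes do not cross in the sense of Scott and Swarup. By \cite[Theorems 2.8 and 2.5]{SS} we obtain:
\begin{itemize}
\item[$(*)$] If no two translates of the planes $P_1,\dots,P_k$ cross, then $\hH$ acts minimally on a tree whose edge stabilisers are, up to commensurability, the stabilisers of these translates.
\end{itemize}
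The stabiliser $\Sigma_e$ in $D$ of an edge $e$ of such a tree is a closed surface group, and is orientable because it preserves the two half-trees. Their preimages under an orbit map are the half-spaces of a plane $P_e$. A finitely generated subgroup crosses $P_e$ if and only if it is not elliptic and its minimal subtree contains $e$. The same applies to $\cR$, so we regard mirrors as planes too.

\begin{lemma}\label{lem:hull}
Let $K\leq\hH$, and let $\cG$ be a union of finitely many $K$-orbits of planes whose stabilisers lie in $K$. Let $\cC$ be a cross-connected component of $\cG$ and $V$ its stabiliser in $K$. Then $V$ is finitely generated and one-ended, and lies at finite Hausdorff distance from $\bigcup\cC$.
\end{lemma}

\begin{proof}
Crossing planes come uniformly close to each other. So $V$ acts with finite quotient and finitely generated vertex stabilisers on the connected graph of crossings in $\cC$, and is finitely generated. Also $\bigcup\cC$ is a finite union of $V$-orbits. Since planes are one-ended, crossing planes have unbounded coarse intersection, so their stabilisers have infinite intersection. Hence, in a $V$-tree with finite edge stabilisers, the stabilisers of the members of $\cC$ all have the same unique fixed vertex. This vertex is fixed by $V$, and Stallings' theorem applies.
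\end{proof}

If $V$ has infinite index, Proposition \ref{prop:kk}(2) applies to $V\cap D$. The complementary components are half-spaces, which we call {\it outer}, of planes $P\preceq V$, which we call the {\it boundary planes} of $V$. No member of $\cG$ crosses a boundary plane. For members of $\cC$ this holds because $\bigcup\cC\preceq V$, and for the others it follows from Lemma \ref{lem:cross}(2).

\begin{prop}\label{prop:tree}
There is a tree $\cT$ as in $(*)$ in which no $S_i$ is elliptic.
\end{prop}

\begin{proof}
The image of $H^1(H;\Q)$ in $\bigoplus H^1(S_i;\Q)$ is Lagrangian, so it projects non-trivially to each summand. Choose an epimorphism $\chi:H\to\Z$ and elements $s_i\in S_i$ with $\chi(s_i)>0$. Extend $\chi$ to $\hH$ by killing the involutions, and let $K$ be the kernel.

\begin{claim}\label{claim:sep}
There are finitely many surface subgroups $\Sigma_l\leq K\cap D$ and a constant $c$ such that any $x,y\in D$ with $\chi(x)>c$ and $\chi(y)<-c$ lie in opposite half-spaces of some plane $g\Sigma_l$ with $g\in K$.
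\end{claim}

\begin{proof}
Put $K_0=K\cap D$, and let $f$ be the indicator function of $\{\chi<0\}$ on $D$. Then $\delta f$ defines a class in $H^1(D;\Z[D/K_0])=H_2(K_0;\Z)$. This class comes from a finitely generated subgroup of $K_0$, and so is a sum of classes coming from the one-ended free factors $A_j$ of that subgroup. Dually,
$$\delta f=\delta f_0+\sum_j\ \sum_{g\in K_0/A_j}g\,\delta f_j ,$$
where $f_0$ has $K_0$-finite support and $\delta f_j$ is $A_j$-invariant with $A_j$-finite support. Evaluate on a path from $y$ to $x$. For large $c$ we find that some $gf_j$ takes different values at $x$ and $y$. Far from $A_j$, the function $f_j$ is constant on each outer half-space of $A_j$. So we may take the $\Sigma_l$ to represent the stabilisers of the boundary planes of the $A_j$.
\end{proof}

Let the {\it level} of $g\Sigma_l$, for $g\in\hH$, be $\chi(g)$. Choose $n$ so large that planes of level greater than $n$ lie in $\{\chi>c\}$ and are far from those of level $0$. Let $\cG$ consist of the planes of levels $0,\dots,n$. Lemma \ref{lem:hull} applies to $\cG$ and $K$.

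Fix $i$. The function $\chi$ is bounded on every plane $P$ considered in this proof. Label its half-spaces so that $s_i^{-m}\in P^-$ for large $m$, and say that $P$ {\it separates} if $s_i^m\in P^+$ for large $m$. By Claim \ref{claim:sep} some member of $\cG$ separates, and by local finiteness only finitely many do.

For each component $\cC$ of $\cG$ with a separating member $P'$, let $P_\cC$ be the boundary plane whose outer half-space contains $s_i^{-m}$ for large $m$. By Lemma \ref{lem:cross}(1), $P_\cC^-\preceq P'^-$. Thus $P_\cC$ separates. Choose $P_i$ among the $P_\cC$ so that $P_i^-$ is minimal for $\preceq$. As it separates, $S_i$ crosses $P_i$.

We show that $P_i\preceq P^-$ for each plane $P$ of level $0$. The two planes do not cross. If $P\preceq P_i^+$, then $P_i^-\preceq P^-$, and we are done. Otherwise $P_i^+\preceq P^\epsilon$ for some $\epsilon$, and we may assume that $\epsilon=+$. Then $P$ separates and $P^-\preceq P_i^-$. If $\cC$ is the component of $P$, we get $P_\cC^-\preceq P^-\preceq P_i^-$. Minimality gives $P_i^-\preceq P^-$ again.

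By Claim \ref{claim:sep}, each plane of level greater than $n$ lies in $P^+$ for some $P$ of level $0$, so it does not cross $P_i$. Hence no plane of non-negative level crosses $P_i$. If $\chi(g)\geq0$, then $gP_j$ lies in a bounded neighbourhood of the union of a cross-connected family of such planes. By Lemma \ref{lem:cross}(2), it does not cross $P_i$. The case $\chi(g)\leq0$ follows by symmetry, and $(*)$ completes the proof.
\end{proof}

From now on we assume that the pair is small. Let $\cT_H\subset\cT$ be the minimal subtree of $H$. We use the fact that a non-trivial minimal action of a closed orientable surface group on a tree, with cyclic edge stabilisers, is dual to a system of disjoint essential simple closed curves. This is \cite[Theorem III.2.6]{MS}, and is elementary for the torus.

\begin{claim}\label{claim:edge}
The minimal subtree of each $S_i$ in $\cT$ is dual to a curve system. For each edge $e$ of $\cT_H$, the stabiliser $H_e$ is the group of a compact orientable surface $F_e$ with non-empty boundary. The components of $\partial F_e$ correspond to the $H_e$-orbits of mirrors $m$ at $o$ which cross $P_e$, and carry the groups $S_m\cap\Sigma_e$.
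\end{claim}

\begin{proof}
Suppose that a mirror $m$ crosses $P_e$. The fixed tree of $r_m$ in $\cT$ is $S_m$-invariant, so it contains $e$. Thus $r_m$ induces an involution of $\Sigma_e$ with fixed subgroup $S_m\cap\Sigma_e$. This is a proper subgroup because the planes cross. The fixed subgroup of a non-trivial involution of a surface group is cyclic: this is clear for $\Z^2$, and otherwise the involution is induced by an isometry of the hyperbolic plane. So the minimal subtrees of $S_m$ in $\cT$ and of $\Sigma_e$ in $\cR$ are dual to curve systems.

Since $H_e$ is the stabiliser of $o$ in $\Sigma_e$, it remains to show that for $e\subset\cT_H$ some mirror at $o$ crosses $P_e$. Suppose not. If $\Sigma_e$ fixes $o$, collapse the edges of $\cT_H$ outside the $H$-orbit of $e$. This splits $H$ over $\Sigma_e$ with every $S_i$ elliptic, contrary to smallness. Otherwise $\Sigma_e$ preserves a subtree of $\cR$ which some mirror separates from $o$. Then $H$ does not cross $P_e$, by Lemma \ref{lem:cross}(1), contrary to $e\subset\cT_H$.
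\end{proof}

\begin{claim}\label{claim:vertex}
The stabiliser $H_v$ of each vertex of $\cT_H$ is free of finite rank.
\end{claim}

\begin{proof}
It is finitely generated because $H$ and the $H_e$ are. If it is not free, it contains a surface subgroup $\Sigma$. Let $\cC$ be the component of $\Sigma$ in the family of all its $\hH$-translates, and let $V$ be the stabiliser of $\cC$. If $g\Sigma$ crosses $\Sigma$, then $g$ fixes both $v$ and $o$, by Lemma \ref{lem:cross}(1). Hence $V\leq H_v$.

Let $P$ be a boundary plane of $V$. By Lemma \ref{lem:cross}(2) it crosses none of its translates, so $(*)$ gives a tree $\cT'$. No mirror crosses a translate of $P$, as $P\preceq H$. So the $S_i$ are elliptic in $\cT'$. By smallness $H$ does not cross $P$, say $H\preceq P^+$. A deep part of $P^-$ then misses $H$, so it lies beyond a single mirror $m$ at $o$. Since $P\preceq P^-$ and $P\preceq H$, we get $P\preceq S_m$. The stabiliser of $P$, which lies in $H_v$, is thus commensurable with $S_m$. This makes $S_m$ elliptic in $\cT$, a contradiction.
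\end{proof}

\begin{proof}[Proof of Theorem \ref{th:pair}]
Model $K(H,1)$ by a graph of spaces $B$ over $\cT_H/H$, with edge spaces $F_e\times I$ and graphs as vertex spaces. Let $\partial$ be the oriented closed surface whose components have the groups $S_i$. The curves on $\partial$ given by Claim \ref{claim:edge} and the components of the $\partial F_e$ are both indexed by the $H$-orbits of crossing pairs $(m,e)$ with $m$ a mirror at $o$. So we may choose the map $\partial\to B$ to send annular neighbourhoods of the curves homeomorphically onto $\bigsqcup\partial F_e\times I$, and the rest of $\partial$ to vertex spaces. Attach the $F_e\times I$ to one side of $\partial\times I$ along these annuli.

The resulting $3$-manifold is orientable. Indeed, a co-orientation of $F_e$ defines a class in $H^1(H;\Z[H/H_e])$ and orients the corresponding curves on $\partial$. The restriction of this class to $\partial$ is dual to the sum of these curves. By duality for the pair, this sum vanishes in $H_1(H;\Z[H/H_e])=H_1(F_e;\Z)$. So it is the boundary of an orientation of $F_e$.

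The boundary components other than $\partial$ are closed orientable surfaces mapping to vertex graphs. A map from such a surface to a graph extends over a handlebody, as one sees by pulling back midpoints of edges. Attach these handlebodies, and let $V_v$ be the union of those lying over the vertex $v$. We obtain a compact orientable $3$-manifold $N$ with $\partial N=\partial$, and a map $N\to B$ extending $\partial\to B$.

Each component of $N$ meets $\partial$, and no proper non-empty union of components of $\partial$ is null-homologous in $B$. So $N$ is connected. The map of pairs has degree one, and hence $\pi_1N\to H$ is onto. The corresponding $H$-cover of $N$ is connected and maps to $\cT_H$, with connected preimages of edge midpoints. As $\cT_H$ is a tree, the preimages of vertices are connected too. Therefore each $V_v$ is connected and $\pi_1V_v\to H_v$ is onto.

Finally we compare Euler characteristics, denoted by $\operatorname{e}$. We have $\operatorname{e}(V_v)\leq\operatorname{e}(H_v)$ for each $v$, while
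$$\sum_v\operatorname{e}(V_v)-\sum_e\operatorname{e}(F_e)=\operatorname{e}(N)=\tfrac12\operatorname{e}(\partial)=\operatorname{e}(H)=\sum_v\operatorname{e}(H_v)-\sum_e\operatorname{e}(F_e).$$
So each $\pi_1V_v\to H_v$ is an epimorphism of free groups of the same finite rank, and thus an isomorphism. It follows that $\pi_1N\to H$ is an isomorphism.
\end{proof}

\section{Drilling a curve on a surface}\label{sec:drill}

In this section we prove Theorem \ref{th:drill}. Let $\Sigma=\pi_1F$ be a surface subgroup containing $C$. Let $M$ be a $K(G,1)$ with finitely many cells in each dimension, $X$ its universal cover and $M_A=X/A$ for $A\leq G$. Fix a fundamental cycle $z$ of $M$, and write $z$ also for its locally finite lifts.

We call a set of cells {\it thin} if it is finite in each dimension, and a subcomplex {\it large} if its complement is thin. In all our complexes, a cell lies in the carrier of only a thin set of cells, where the carrier of a cell is the smallest subcomplex containing it. Maps are cellular, and properness is understood one skeleton at a time. Cap products are defined by cellular diagonals which respect carriers. We fix such a diagonal on $M$, lift it to covers, and extend it whenever cells are added.

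The first lemma is a form of the compact core construction of \cite{KK}. We include a proof because $M$ need not be finite.

\begin{lemma}\label{lem:collar}
There is a complex $M^\sharp=M_-\cup F\times[-1,1]\cup M_+$, properly homotopy equivalent to $M_\Sigma$, such that $M_\pm$ meets the product in $F\times\{\pm1\}$ and deformation retracts to it. The image of $z$ restricts to an orientation of the product, and the universal covers of $M_\pm$ have $H^*_c=0$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:kk}(1), $M_\Sigma$ has two ends. Choose a large subcomplex $U=U_+\sqcup U_-$ with $U_\pm$ connected and infinite. Let $N$ be a finite connected $2$-dimensional subcomplex which carries $\Sigma$ and contains all cells of dimension at most $2$ outside $U$. Attach finitely many $2$-cells to get $N'$ with $\pi_1N'=\Sigma$. By van Kampen's theorem,
$$\Sigma=\pi_1(U_+\cup N')*_\Sigma\pi_1(U_-\cup N'),$$
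so both factors equal $\Sigma$.

With coefficients in $\Z\Sigma$, the complex $C_*(M_\Sigma,U)$ has finite type and $C_*(M_\Sigma)\simeq C_*(F)$. So $C_*(U_\pm)$ is a summand of a complex of finite type up to homotopy. The same then holds for the mapping cone of the map to $C_*(F)$, and continues to hold after finitely many cells are attached. The lowest non-zero homology module of such a cone is finitely generated. By the Hurewicz theorem, we can therefore attach a thin set of cells to $U_\pm\cup N'$ so that the map to $F$ becomes a homotopy equivalence. Let $M_\pm$ be the mapping cylinder of a homotopy inverse.

Now $M^\sharp$ and $M_\Sigma$ both contain $U$ as a large subcomplex, and have homotopy equivalences to $F$ which agree on $U$. So they are homotopy equivalent relative to $U$, and hence properly.

The image of $z$ is $n$ times an orientation on the product, for some $n$. The class in $H^1_c(M_\Sigma;\Z)\cong H_2(\Sigma;\Z)=\Z[F]$ given by the two ends is dual to $\pm n[F]$. It is a generator, since it is non-zero and the quotient by it embeds in the torsion-free group $H^1(\Sigma;\Z)$. So $n=\pm1$. Thus the Mayer--Vietoris map $H^2_c(\widetilde F)\to H^3_c(\widetilde M^\sharp)$ is an isomorphism. As $H^*_c(\widetilde M^\sharp)=H^*(G;\Z G)$, the last assertion follows.
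\end{proof}

The cover $M_C^\sharp$ contains the product of an open annulus with $[-1,1]$. Let $\tau$ be the product of a compact core annulus with $[-1,1]$, made into a subcomplex by subdivision. Put $T=\partial\tau$ and $W^\sharp=M^\sharp_C\setminus\operatorname{int}\tau$, and let $\mu\in\pi_1T$ be the meridian.

The inclusion $T\to W^\sharp$ is a homotopy equivalence. The universal cover of $W^\sharp$ is a chain of copies of $\widetilde M_\pm$, joined by products of closed half-planes with intervals. All these pieces and their intersections have $H_c^*=0$, and hence so does their union. So $H^*_c(\widetilde W^\sharp,\widetilde T)$ is $\Z$ in degree $3$ and zero otherwise. The image of $z$ restricts to a chain $z^\sharp$ on $W^\sharp$ with boundary $\pm[T]$. Therefore
\begin{equation}\label{eq:local}
\cap\, z^\sharp:H^k_c(W^\sharp,T;\Z\pi_1T)\to H_{3-k}(W^\sharp;\Z\pi_1T)
\end{equation}
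is an isomorphism for all $k$.

The complex $W^\sharp$ differs from $M_C$ along a whole infinite annulus. The next lemma confines the difference to a thin set.

\begin{lemma}\label{lem:local}
There are a large subcomplex $W\subset M_C$ and a complex $W^+\supset T$, obtained by attaching a thin set of cells to $W$, such that $T\to W^+$ is a homotopy equivalence. Moreover \eqref{eq:local} holds for $(W^+,T)$ and a locally finite relative cycle $z^+$ which equals $z$ outside a finite set.
\end{lemma}

\begin{proof}
Let $u:M_C\to M_C^\sharp$ and $v:M^\sharp_C\to M_C$ be the lifted proper homotopy equivalences. Both complexes have one end, as $H^1_c(M_C;\Z)=H_2(C;\Z)=0$. Choose large connected subcomplexes $W$, $W_1^\sharp$, $W_1$ in turn, as follows.
\begin{itemize}
\item $W\subset M_C$ and $u(W)\subset W^\sharp$.
\item $W_1^\sharp\subset W^\sharp\setminus T$ and $v(W_1^\sharp)\subset W$, and the homotopy $uv\simeq1$ moves $W_1^\sharp$ inside $W^\sharp$.
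\item $W_1\subset W$ and $u(W_1)\subset W_1^\sharp$, and the homotopy $vu\simeq1$ moves $W_1$ inside $W$.
\end{itemize}
Form $Z$ by attaching $W^\sharp$ to $W$ along $v|_{W_1^\sharp}$, and let $\alpha:W^\sharp\to Z$ be the natural map. Then $W$ is large in $Z$. By homotopy extension, $u|_W$ extends to $\beta:Z\to W^\sharp$ with $\beta\alpha\simeq1$ relative to $T$. The inclusion $W_1\to Z$ is homotopic to $\alpha u$, so it factors through $W^\sharp\simeq T$.

As $W_1$ is large, it follows that $\pi_1Z$ is finitely generated. So we can kill the kernel of the epimorphism $\beta_*:\pi_1Z\to\pi_1T$ by finitely many $2$-cells. With coefficients in $\Z\pi_1T$, the map $H_i(W_1)\to H_i(Z)$ vanishes for $i>0$. Hence $H_i(Z)$ embeds in $H_i(Z,W_1)$, and is finitely generated because $\Z\pi_1T$ is Noetherian. This remains true after finitely many cells are attached. Killing these modules in turn, we obtain $W^+$ and a homotopy equivalence $\beta:W^+\to W^\sharp$ with inverse $\alpha$.

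The map $\alpha$ is proper. It induces an isomorphism on cohomology with local coefficients. It also does so on the direct limit of the cohomology of large subcomplexes, since it agrees with $v$ on $W^\sharp_1$. By the five lemma it induces an isomorphism on $H^*_c$, so \eqref{eq:local} holds for $\alpha_*z^\sharp$. Outside a finite set this chain equals $v_*u_*z=z+\partial b$, with $b$ locally finite. Subtracting the boundary of $b|_W$ gives $z^+$.
\end{proof}

Since $C$ is separable, any finite subcomplex of $M_C$ embeds in $M_{G'}$ for some finite index subgroup $G'\geq C$ \cite[Lemma 1.4]{Sc}. From now on we keep only $10$-skeleta. Passing from $M_C$ to $W^+$ then consists of deleting finitely many cells and adding finitely many others. We say that $G'$ is {\it deep enough} if a sufficiently large finite subcomplex embeds. For such $G'$ we can make the same deletions and additions in $M_{G'}$. This gives a finite complex $E\supset T$, with a relative cycle $z_E$ made from $z^+$ and $z$.

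\begin{lemma}\label{lem:global}
If $G'$ is deep enough, then

$(1)$ $\pi_1E/\ncl{\mu}\cong G'$, with $\pi_1T$ mapping onto $C$;

$(2)$ $\cap\, z_E:H^k(E,T;\Lambda)\to H_{3-k}(E;\Lambda)$ is an isomorphism for every local system $\Lambda$ and $-2\leq k\leq5$.
\end{lemma}

\begin{proof}
(1) Choose a finite subcomplex $N\subset M_C$ containing the deleted cells and the cells of $W$ to which new ones are attached. Let $\widehat N\subset W^+\cup\tau$ be obtained from $N$ by making the modification and adding $\tau$. We take $N$ so large that both are connected and their groups map onto $C=\pi_1M_C=\pi_1(W^+\cup\tau)$. The resulting maps to $S^1$ agree up to homotopy on $N\cap W$, because $\beta|_W=u$.

The kernels of the two maps to $C$ are finitely normally generated, so they die in $M_{G'}$ and in $E\cup\tau$ respectively if $G'$ is deep enough. Let $O$ be $M_{G'}$ with the deleted cells removed. Then $\pi_1M_{G'}$ and $\pi_1(E\cup\tau)$ are both the fundamental group of the homotopy pushout of $O\leftarrow N\cap W\to S^1$.

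(2) Consider the mapping cones $K(X)$, $K(W^+)$ and $K(E)$ of the cap products with $z$, $z^+$ and $z_E$, defined on finitely supported cochains, relative to $T$ in the last two cases. The first two are acyclic complexes of free modules over $\Z G$ and $\Z\pi_1T$. These rings have finite global dimension, so there are equivariant chain contractions $h$ and $h^+$. We take $K(E)$ with coefficients in $\Lambda$, and must show that it is acyclic in degrees $-2,\dots,6$.

In these and adjacent degrees, $h$ and the differential $d$ move supports a bounded distance. For each $r$ there is an $r'$ such that loops in an $r$-ball of $X$ contract in the concentric $r'$-ball. If the $r'$-ball projects into $O$, then $\Lambda$ is canonically trivialised on the $r$-ball. Thus $h$ defines an operator on $K(E)$ at all cells far enough from the modification, and $dh+hd=1$ there. The necessary distance depends on neither $G'$ nor $\Lambda$.

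Let $c$ be a cycle of $K(E)$. Write $c=c_0+c_1$, where $c_1$ is the part supported on these far cells. Then $c$ is homologous to
$$c'=c-dhc_1=c_0+hdc_1=c_0-hdc_0 .$$
So $c'$ is supported in the copy of a finite subcomplex $L_0\subset W^+$ which depends on none of $c$, $G'$, $\Lambda$.

Choose a finite connected subcomplex $L_1\supset L_0\cup T$ of $W^+$ containing all cells involved in the identity $dh^++h^+d=1$ on $L_0$. Choose a finite subcomplex $L_2$ in which the kernel of $\pi_1L_1\to\pi_1W^+$ dies. If $G'$ is deep enough, then $E$ contains a copy of $L_2$ and of all adjacent cells, as in $W^+$. On $L_1$, the system $\Lambda$ is then the restriction of a local system on $W^+$, and $K(E)$ agrees with $K(W^+)$ taken with these coefficients. Hence $c'=dh^+c'$ in $K(E)$.
\end{proof}

It remains to pass from $\pi_1E$ to a quotient in which $\ncl\mu$ is locally indicable. The argument goes back to Strebel \cite{St1}. We use the theorem of Howie and Schneebeli \cite{HS}: if $\Gamma$ is locally indicable and $k$ is a field, then a map of projective $k\Gamma$-modules which is injective on coinvariants is injective.

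\begin{proof}[Proof of Theorem \ref{th:drill}]
Let $\Gamma_0=\ncl\mu\leq\pi_1E$. A residually locally indicable group is locally indicable. So $\Gamma_0$ has a smallest normal subgroup $R$ for which $\Gamma=\Gamma_0/R$ is locally indicable, and $R$ is normal in $\pi_1E$. Put $\Pi=\pi_1E/R$, so that $\Pi/\Gamma=G'$.

Let $C_*$ be the chain complex of the universal cover of $E$. By Lemma \ref{lem:global}(2), $H_i(E;\Lambda)=0$ for $3\leq i\leq5$ and all $\Lambda$. The case $i=3$ shows that $P_2=C_2/\partial C_3$ is flat. Being finitely presented, it is projective. The group $H_2(E;\Lambda)$ is the kernel of $\Lambda\otimes P_2\to\Lambda\otimes C_1$.

For any field $k$ we have $H_2(E;kG')=H^1(E,T;kG')=0$. Indeed, $H^0(T;kG')=0$ because $C$ is infinite. A cocycle on $\pi_1E$ which is a coboundary on $T$ vanishes on $\mu$, and hence on $\Gamma_0$. So its class comes from $H^1(G';kG')=0$.

By the theorem of Howie and Schneebeli, $H_2(E;k\Pi)=0$ for every field $k$. Consequently $H_2(E;\Z\Pi)=0$, and $R/[R,R]=H_1(E;\Z\Pi)$ is torsion-free. Then $\Gamma_0/[R,R]$ is locally indicable, so $R$ is perfect by minimality.

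Thus the $\Pi$-cover of $E$ is acyclic through degree $5$, and $P_2\to C_1\to C_0$ induces a finite projective resolution over $\Z\Pi$. So $\Pi$ is $FP$ and $\operatorname{cd}\Pi\leq2$. In particular $\Pi$ is torsion-free and $\Pi\neq G'$, so $\mu$ has infinite order in $\Pi$. It follows that $\pi_1T$ injects. Finally, $(E,T)$ computes the homology and cohomology of $(\Pi,\pi_1T)$ in degrees at most $4$, and the latter vanish in higher degrees. By Lemma \ref{lem:global}(2), $(\Pi,\pi_1T)$ is an orientable $PD(3)$ pair.
\end{proof}

\section{Characterisation of $3$-manifold groups}\label{sec:end}

A $PD(3)$ group which has a closed $3$-manifold group as a finite index subgroup is itself the group of a closed aspherical $3$-manifold. This is a consequence of geometrisation (see \cite[\S5]{GMW}, \cite[\S5]{Hil}). So in proving that $G$ is such a group we may pass to a finite index subgroup. The hypotheses of both theorems are preserved, since a torsion-free virtually free group is free.

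\begin{proof}[Proof of Theorem \ref{th:resp}]
We may assume that $G$ is orientable and residually $p$. Let $G'$, $\Pi$ and $\mu$ be given by Theorem \ref{th:drill}, and let $D$ be the double of $\Pi$. The kernel of $D\to\Pi\to G'$ is free-by-(locally indicable), and hence locally indicable. As $\Pi$ has infinite index in $D$, it is locally indicable by Proposition \ref{prop:li}(2). By Theorem \ref{th:pair}, $(\Pi,\Z^2)$ is realised by a compact orientable $3$-manifold with torus boundary. Its Dehn filling along $\mu$ is a closed $3$-manifold with fundamental group $G'$.
\end{proof}

\begin{lemma}\label{lem:sep}
Let $G$ be a finitely generated torsion-free linear group which does not contain $\Z^2$. If the field has characteristic $p>0$, assume that $G$ is residually $p$. If $g\in G$ has an eigenvalue of infinite order, then $\langle g\rangle$ is separable.
\end{lemma}

\begin{proof}
Since $G$ is residually finite, the closure $\overline C$ of $\langle g\rangle$ is abelian, and therefore locally cyclic. A common eigenvector gives a character $\lambda:\overline C\to K^\times$, with $K$ a finitely generated field and $\lambda(g)$ of infinite order. It embeds $\overline C$ in the quotient of $K^\times$ by its torsion, which is free abelian. So $\overline C=\langle r\rangle$ and $g=r^m$ with $m\geq1$. In characteristic $p$ we have $p\nmid m$, as $r$ survives in a finite $p$-quotient.

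Let $A\subset K$ be a finitely generated ring containing $\lambda(r)^{\pm1}$ and the matrix entries of $G$. In some finite residue field of $A$, the order of $\lambda(r)$ is divisible by $m$. If $\lambda(r)$ is algebraic over $\Q$, this follows from Schinzel's theorem \cite{Sch} that $\lambda(r)^N-1$ has a primitive prime divisor for all large $N$. Otherwise $\lambda(r)$ is transcendental over the prime field, and specialises to a primitive $N$th root of unity for all large $N$ prime to the characteristic. So $r$ has order divisible by $m$ in a finite quotient of $G$. There it is a power of $r^m$, which forces $m=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
The conditions are necessary by the results recalled at the start of the introduction, since a surface subgroup has infinite index and is not free.

Conversely, suppose that $G$ satisfies them. A finitely generated linear group is virtually residually $p$ for some $p$, which is the characteristic if that is positive \cite[Theorem 4.7]{We}. So we may assume that $G$ is orientable and residually $p$. By Proposition \ref{prop:li}, its finitely generated subgroups of infinite index are locally indicable and $FP$. One of them is not free, so $G$ has a surface subgroup $\Sigma$ by Proposition \ref{prop:kk}.

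Suppose first that $G$ contains $\Z^2$. By the torus theorem (\cite{DS}, \cite{Bow}), $G$ is a Seifert manifold group or splits over $\Z^2$. In the second case the vertex groups form locally indicable $PD(3)$ pairs \cite[\S8]{BE}. We realise these by Theorem \ref{th:pair} and glue along the tori.

Suppose now that $G$ does not contain $\Z^2$. A finitely generated linear group all of whose eigenvalues are roots of unity is virtually unipotent, which $\Sigma$ is not. So some $g\in\Sigma$ has an eigenvalue of infinite order. By Lemma \ref{lem:sep}, $\langle g\rangle$ is separable in $G$, and Theorem \ref{th:resp} applies.
\end{proof}

\begin{thebibliography}{BLLS}

\bibitem[AF]{AF} M. Aschenbrenner, S. Friedl, {\it $3$-manifold groups are virtually residually $p$}, Mem. Amer. Math. Soc. 225 (2013).

\bibitem[BLLS]{BLLS} N. Bergeron, P. Linnell, W. L\"uck, R. Sauer, {\it On the growth of Betti numbers in $p$-adic analytic towers}, Groups Geom. Dyn. 8 (2014).

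\bibitem[BE]{BE} R. Bieri, B. Eckmann, {\it Relative homology and Poincar\'e duality for group pairs}, J. Pure Appl. Algebra 13 (1978).

\bibitem[Bow]{Bow} B. Bowditch, {\it Planar groups and the Seifert conjecture}, J. Reine Angew. Math. 576 (2004).

\bibitem[DS]{DS} M. Dunwoody, E. Swenson, {\it The algebraic torus theorem}, Invent. Math. 140 (2000).

\bibitem[GH+]{GH} D. Groves, P. Ha\"issinsky, J. Manning, D. Osajda, A. Sisto, G. Walsh, {\it Drilling hyperbolic groups}, arXiv:2406.14667.

\bibitem[GMW]{GMW} D. Groves, J. Manning, H. Wilton, {\it Recognizing geometric $3$-manifold groups using the word problem}, arXiv:1210.2101.

\bibitem[Ham]{Ham} E. Hamilton, {\it Abelian subgroup separability of Haken $3$-manifolds and closed hyperbolic $n$-orbifolds}, Proc. London Math. Soc. 83 (2001).

\bibitem[Hem]{Hem} J. Hempel, {\it $3$-manifolds}, Ann. of Math. Studies 86, 1976.

\bibitem[Hil]{Hil} J. Hillman, {\it Some questions on subgroups of $3$-dimensional Poincar\'e duality groups}, arXiv:1608.01407.

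\bibitem[HS]{HS} J. Howie, H. Schneebeli, {\it Homological and topological properties of locally indicable groups}, Manuscripta Math. 44 (1983).

\bibitem[JL]{JL} A. Jaikin-Zapirain, M. Linton, {\it On the coherence of one-relator groups and their group algebras}, Ann. of Math. 201 (2025).

\bibitem[JLA]{JLA} A. Jaikin-Zapirain, D. L\'opez-\'Alvarez, {\it The strong Atiyah and L\"uck approximation conjectures for one-relator groups}, Math. Ann. 376 (2020).

\bibitem[KM]{KM} J. Kahn, V. Markovic, {\it Immersing almost geodesic surfaces in a closed hyperbolic three manifold}, Ann. of Math. 175 (2012).

\bibitem[KK1]{KK} M. Kapovich, B. Kleiner, {\it Coarse Alexander duality and duality groups}, J. Differential Geom. 69 (2005).

\bibitem[KK2]{KK2} M. Kapovich, B. Kleiner, {\it The weak hyperbolization conjecture for $3$-dimensional $CAT(0)$ groups}, Groups Geom. Dyn. 1 (2007).

\bibitem[Lu]{Lu} W. L\"uck, {\it $L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

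\bibitem[Mar]{Mar} V. Markovic, {\it Criterion for Cannon's conjecture}, Geom. Funct. Anal. 23 (2013).

\bibitem[MS]{MS} J. Morgan, P. Shalen, {\it Valuations, trees, and degenerations of hyperbolic structures, I}, Ann. of Math. 120 (1984).

\bibitem[OA1]{OA1} OpenAI, {\it A modulus proof of Cannon's conjecture}, preprint, github.com/openai/math, 2026.

\bibitem[OA2]{OA2} OpenAI, {\it A PD4 group without an aspherical manifold model}, preprint, github.com/openai/math, 2026.

\bibitem[Sch]{Sch} A. Schinzel, {\it Primitive divisors of the expression $A^n-B^n$ in algebraic number fields}, J. Reine Angew. Math. 268/269 (1974).

\bibitem[Sc]{Sc} P. Scott, {\it Subgroups of surface groups are almost geometric}, J. London Math. Soc. 17 (1978).

\bibitem[SS1]{SS} P. Scott, G. Swarup, {\it Splittings of groups and intersection numbers}, Geom. Topol. 4 (2000).

\bibitem[SS2]{SS2} P. Scott, G. Swarup, {\it Regular neighbourhoods and canonical decompositions for groups}, Ast\'erisque 289 (2003).

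\bibitem[St1]{St1} R. Strebel, {\it Homological methods applied to the derived series of groups}, Comment. Math. Helv. 49 (1974).

\bibitem[St2]{St2} R. Strebel, {\it A remark on subgroups of infinite index in Poincar\'e duality groups}, Comment. Math. Helv. 52 (1977).

\bibitem[Wa]{Wa} C. T. C. Wall, {\it Poincar\'e duality in dimension $3$}, Geom. Topol. Monogr. 7 (2004).

\bibitem[We]{We} B. Wehrfritz, {\it Infinite linear groups}, Springer, 1973.

\bibitem[Wi]{Wi} D. Wise, {\it Linearity of graph manifold groups}, arXiv:2610.13801.

\bibitem[WY]{WY} X. Wu, S. Ye, {\it $3$-manifold groups are linear}, arXiv:2610.17608.

\end{thebibliography}

\end{document}
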